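\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath}

\newcommand{\s}{\mathbb{S}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Hq}{\mathbb{H}}
\newcommand{\db}{\bar\partial}
\DeclareMathOperator{\Index}{Index}
\DeclareMathOperator{\re}{Re}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}

\begin{document}

\title{Second variation of complete minimal surfaces in spheres}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Complete non-compact minimal surfaces of a conformally round $4$-sphere with positive scalar curvature are shown to have infinite index. This fails in every higher dimension, and from dimension six on it fails for the round metric itself.
\end{abstract}

\maketitle

\section{Introduction}

Simons \cite{Si} proved that no compact minimal submanifold of a round sphere is stable. For a complete non-compact surface, one expects positive ambient curvature to produce infinitely many unstable directions. But the area may grow exponentially and the topology may be infinite, so the usual test sections cannot simply be cut off.

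In {\it codimension one}, the work of Fischer-Colbrie, Schoen, L\'opez and Ros \cite{FCS,FC,LR} confirms this expectation for two-sided surfaces in $3$-manifolds with uniformly positive scalar curvature. Building on Ros \cite{R}, Urbano \cite{U} proved that every complete non-compact minimal surface of $\s^3$, one-sided or not, has infinite index. He obtained the same conclusion in $\R\mathbb P^3$, $\s^2\times\R$ and $\s^2\times\s^1$.

In {\it higher codimension}, Micallef \cite{M} showed that complete oriented parabolic stable minimal surfaces of $\R^4$ are holomorphic, and parabolicity has recently been removed in \cite{X}. M.~Li \cite{L} excluded complete stable surfaces uniformly conformal to $\C$ in orientable $4$-manifolds with uniformly positive isotropic curvature. On the other hand, Chow and Wang \cite{CW} showed that a positive lower bound on the isotropic curvature does not control the radius of stable discs. Compact stable submanifolds of conformally round spheres were studied by Franz and Trinca \cite{FT}.

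Here we ask in which dimensions Urbano's theorem for $\s^3$ remains true. Surfaces are connected and immersed, and nothing is assumed about their orientability, topology, curvature or area growth. We obtain the following results.
\begin{quote}
{\it If $\s^4$ carries a conformally round metric of positive scalar curvature, all its complete non-compact minimal surfaces have infinite index.}
\end{quote}
\begin{quote}
{\it For each $n\geq5$, some conformally round metric of positive scalar curvature on $\s^n$ admits a complete non-compact stable minimal surface.}
\end{quote}
\begin{quote}
{\it For each $n\geq6$, the round sphere $\s^n$ contains complete non-compact stable minimal surfaces.}
\end{quote}
The first statement comes from a sharp spectral estimate, Theorem~\ref{thm:four}, which also contains Urbano's theorem for $\s^3$. In the conformally round class the dimension bound is thus optimal. For the round metric, the single case of $\s^5$ is not decided here.

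The proof in dimension four uses twistor spinors in place of the harmonic vector fields of \cite{R,U}. The averaging involved descends from \cite{M}. For other uses of spinors in second variation problems see \cite{St} and, for compact surfaces of $\s^4$, \cite{CLW}. The examples in $\s^6$ are made of holomorphic curves for different complex structures of $\R^6$, joined by small necks. The idea of deforming holomorphic curves into non-holomorphic stable surfaces appears in \cite{AMP}, and the necks are opened in the manner of Traizet \cite{T}.

\section{Spinors and holomorphic bundles on surfaces}

Throughout, $\|\cdot\|$ is an $L^2$ or $\ell^2$ norm, and $c,C$ are positive constants which may change from line to line.

We first recall some facts about spinors (see \cite{BFGK}). Let $\s^4$ carry a conformally round metric. A local spin frame identifies $T\s^4$ and the half-spinor bundles $\mathcal S^\pm$ with the quaternions $\Hq$. For $f\in\mathcal S^+$ and $\psi\in\mathcal S^-$, Clifford multiplication is $X\cdot f=-\bar Xf$, $X\cdot\psi=X\psi$, and $f\bar\psi$ is a well-defined tangent vector. Right multiplication by $\Hq$ is parallel.

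Let $\mathcal T^\mp$ be the spaces of {\it twistor spinors}, that is, of sections $\psi$ of $\mathcal S^-$ and $\varphi$ of $\mathcal S^+$ satisfying
\[
\nabla_X\psi=\bar X\psi',\qquad \nabla_X\varphi=X\varphi'
\]
for some spinors $\psi',\varphi'$. If the metric is $e^{2u}|dx|^2$ in a stereographic coordinate $x\in\Hq$, they are
\[
\psi=e^{u/2}(q_1+\bar xq_2),\qquad \varphi=e^{u/2}(q_3+xq_4),\qquad q_i\in\Hq .
\]
The values $(\psi,\psi')$ and $(\varphi,\varphi')$ at any one point can be prescribed. The function
\begin{equation}\label{eq:pair}
\langle\psi,\varphi'\rangle-\langle\psi',\varphi\rangle=\langle q_1,q_4\rangle-\langle q_2,q_3\rangle
\end{equation}
is constant, and puts the real vector spaces $\mathcal T^\mp$ in duality. Let $d_y$ denote chordal distance to $y\in\s^4$. If the coordinate is centred at $y$, then $e^{u/2}|x|$ and $e^{u/2}$ are comparable to $d_y$ and $d_{-y}$, uniformly in $y$.

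Let $\Sigma$ be a minimal surface of $\s^4$. On the restriction of $\mathcal S=\mathcal S^+\oplus\mathcal S^-$ to $\Sigma$ we have the operator $D=e_1\cdot\nabla_{e_1}+e_2\cdot\nabla_{e_2}$, where $\{e_1,e_2\}$ is an orthonormal tangent frame. No orientation of $\Sigma$ is needed.

Take a local frame in which the tangent plane is $\C$ and the normal plane is $\C j$. Since the second fundamental form is symmetric and trace-free, it reads $\sigma(X,Y)=(A\bar X\bar Y-BXY)j$ with $A,B$ complex. Correspondingly,
\[
\nabla_Xf=\nabla^0_Xf+A\bar Xjf,\qquad \nabla_X\psi=\nabla^0_X\psi+BXj\psi ,
\]
where $\nabla^0$ commutes with left multiplication by $i$ and induces the tangent and normal connections. Write $\nabla^0_X=X\partial+\bar X\db$. Then $D=-2\partial$ on $\mathcal S^+$ and $D=2\db$ on $\mathcal S^-$, so $D$ is a formally self-adjoint Dirac operator. Twistor spinors satisfy
\begin{equation}\label{eq:tw}
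\partial\psi=-Bj\psi,\qquad \partial\varphi=\varphi' .
\end{equation}

The next two lemmas are needed only for the examples in $\s^6$. In them, $S$ is a compact Riemann surface of genus $g\geq3$, with canonical bundle $K$.

\begin{lemma}\label{lm:disc}
Let $M\to S$ be a line bundle of degree $g-1$, and fix $a\in S$ and a disc around $a$. On the universal covering, let $x$ run over the lifts of $a$, and let $f$ be a compactly supported $H^1$ section of $M$ which is holomorphic over that disc. Then
\begin{enumerate}
\item $\|f\|^2\leq C\big(\sum_x|f(x)|^2+\|\db f\|^2\big)$;
\item $\sup_x|f(x)|^2\leq\varepsilon\|f\|^2+C_\varepsilon\|\db f\|^2$ for every $\varepsilon>0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Give a line bundle of degree $\beta(2g-2)$ a metric of constant curvature. On the upper half-plane its sections are functions $F$, with squared norm $\int|F|^2y^{2\beta-2}$. For $0\leq\beta<1/2$, $k\in\R$ and $F\in C_0^\infty(0,\infty)$,
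\[
(\tfrac12-\beta)^2\int|F|^2y^{2\beta-2}dy\leq\int|F'+kF|^2y^{2\beta}dy .
\]
For $k\geq0$ this follows by integrating $\re\, y^{2\beta-1}\bar F(F'+kF)$ by parts. For $k<0$, expanding the square shows that the right side is at least its value for $k=0$. By Fourier transform in the horizontal variable, $\|f\|\leq C\|\db f\|$ for such a bundle. To get (1), subtract from $f$ a fixed bump section times $f(x)$ at each $x$, and apply this inequality to $M(-a)$.

If (2) failed, deck transformations and a weak limit would give a non-zero $L^2$ holomorphic section with $\beta=1/2$. But $\int|F|^2(1-|z|^2)^{-1}=\infty$ for every holomorphic $F\neq0$ on the unit disc.
\end{proof}

\begin{lemma}\label{lm:bundle}
Let $M$ have degree $g-1$, and put $M'=KM^{-1}$ and $N=M\oplus M'$. There is an exact sequence of holomorphic bundles
\[
0\longrightarrow K^{-1}\stackrel{\phi}{\longrightarrow}E\longrightarrow N\longrightarrow0
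\]
in which $E$ is flat, with irreducible holonomy in $SU(3)$.
\end{lemma}

\begin{proof}
Stable bundles with trivial determinant come from irreducible special unitary representations \cite{NS}. So it suffices to show that a generic extension is stable.

A subbundle of rank $r\in\{1,2\}$ and degree $\geq0$ cannot contain $K^{-1}$, because $N$ has no line subbundle of degree $\geq2g-2$. Hence it maps isomorphically onto a subsheaf $F\subset N$. The extension class then lies in the kernel of the surjection $\mathrm{Ext}^1(N,K^{-1})\to\mathrm{Ext}^1(F,K^{-1})$, which has codimension at least $3r(g-1)$ by Riemann--Roch.

For $r=2$, $N/F$ has length at most $2g-2$, so $F$ depends on at most $4(g-1)$ parameters. For $r=1$, $F$ is given by the divisor of a non-zero map to one summand and by a map to the other, so it depends on at most $(g-1)+g$ parameters. Both numbers are less than $3r(g-1)$.
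\end{proof}

\section{Jacobi operator}

Let $\Phi$ be a minimal immersion of a surface $\Sigma$. The quadratic form of its Jacobi operator is
\[
Q(\eta)=\int_\Sigma|\nabla^\perp\eta|^2-|\langle\sigma,\eta\rangle|^2-\sum_{i=1}^2\bar R(e_i,\eta,\eta,e_i),
\]
for compactly supported normal sections $\eta$. The number $\Index(\Phi)$ is the supremum of the dimensions of the subspaces on which $Q$ is negative definite, and $\Phi$ is {\it stable} if $Q\geq0$.

In a conformally round $\s^4$ with scalar curvature $\rho$, we set
\[
Q_0(\eta)=Q(\eta)+\int_\Sigma\frac\rho6|\eta|^2,
\]
and denote the associated bilinear form by the same letter.

\begin{lemma}\label{lm:id}
Let $f$ and $h$ be compactly supported sections of $\mathcal S^+$ and $\mathcal S^-$ along $\Sigma$.
\begin{enumerate}
\item For any $\psi\in\mathcal T^-$, the sections $\eta_q=(f\,\overline{\psi q})^\perp$, $q\in\{1,i,j,k\}$, satisfy
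\[
\sum_q|\eta_q|^2=2|\psi|^2|f|^2,\qquad\sum_qQ_0(\eta_q)=2\int_\Sigma|\psi|^2|Df|^2 .
\]
The same holds with the two chiralities interchanged.
\item If $\{\psi_l\}$ and $\{\varphi_l\}$ are bases of $\mathcal T^-$ and $\mathcal T^+$, dual for \eqref{eq:pair}, then
\[
\sum_lQ_0\big((f\bar\psi_l)^\perp,(\varphi_l\bar h)^\perp\big)=4\int_\Sigma\langle Df,h\rangle .
\]
\end{enumerate}
\end{lemma}

\begin{proof}
The identities can be checked on the oriented covering. Write $\eta=Vj$. Then $|\langle\sigma,\eta\rangle|^2=2|A\bar V-\bar BV|^2$. As the Weyl tensor vanishes, the ambient curvature term of $Q$ has trace $\rho/3$ on the normal plane, and the Ricci equation has no ambient term. That equation gives
\[
\int|\nabla^\perp\eta|^2=\int4|\partial V|^2+2(|A|^2-|B|^2)|V|^2 .
\]
Hence, as in \cite{MW},
\begin{equation}\label{eq:Q0}
Q_0(\eta)=\int_\Sigma4|\partial V|^2-4|B|^2|V|^2+\re(\Theta\bar V^2),
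\end{equation}
where $\Theta$ does not depend on $\eta$. For the round metric $\Theta=4AB$.

Write $f=f_1+f_2j$ and $\psi=\psi_1+\psi_2j$ with complex components. Then $f\bar\psi=H(f,\psi)+\omega(f,\psi)j$, where $H=f_1\bar\psi_1+f_2\bar\psi_2$ and $\omega=f_2\psi_1-f_1\psi_2$. By \eqref{eq:tw}, $V=\omega(f,\psi)$ satisfies
\[
\partial V=\omega(\partial f,\psi)+B\,H(f,\psi).
\]
The first term is complex linear in $\psi$ and the second is antilinear. The four spinors $\psi q$ are orthogonal and have length $|\psi|$. Summing over them,
\[
\sum|V|^2=2|\psi|^2|f|^2,\quad\sum V^2=0,\quad\sum|\partial V|^2=2|\psi|^2(|\partial f|^2+|B|^2|f|^2).
\]
This proves (1). Reversing the orientation of $\s^4$ interchanges the chiralities.

For (2), $W=\omega(\varphi,h)$ satisfies $\partial W=\omega(\varphi',h)+\omega(\varphi,\partial h)$. At a given point, the sum over $l$ of the polarized integrands of \eqref{eq:Q0} is independent of the dual bases. Choose the basis with $(\psi,\psi')=(q,0),(0,q)$ at that point. Its dual has $(\varphi,\varphi')=(0,q),(-q,0)$. For the last four pairs $V=\partial V=0$. For the first four, $W=0$ and $\partial W=\omega(q,h)$. So the sum is
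\[
4\re\sum_q\big(\omega(\partial f,q)+BH(f,q)\big)\overline{\omega(q,h)}=-8\re H(\partial f,h)=4\langle Df,h\rangle.\qedhere
\]
\end{proof}

Now let $\Phi:\Sigma\to\R^n$ be a conformal minimal immersion of a Riemann surface, and let $\Omega=\partial\Phi$. A dot denotes the complex bilinear product, and $\|\xi\,d\bar z\|^2=\int|\xi|^2dx\,dy$. For a map $\eta:\Sigma\to\R^n$ and a $\C^n$-valued $(0,1)$-form $\xi$, both compactly supported, put
\[
\mathcal E(\eta,\xi)=\|\db\eta\|^2-4\re\langle\db\eta,\xi\rangle+2\|\xi\|^2 .
\]
The next lemma is a form of the known relation between the second variations of area and energy (see \cite{EM}).

\begin{lemma}\label{lm:E}
\begin{enumerate}
\item If $\eta$ is normal, then $Q(\eta)=4\mathcal E(\eta,\mu\Omega)$ for a compactly supported Beltrami differential $\mu$.
\item For any compactly supported $U:\Sigma\to\C^n$,
\[
\mathcal E(\eta+2\re U,\xi+\db U)=\mathcal E(\eta,\xi)-2\re\int(U_{\bar z}+2\xi)\cdot U_z\,dx\,dy .
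\]
\item For any compactly supported $(1,0)$ vector field $Z$, the change $(\eta,\mu)\mapsto(\eta-2\re\Omega(Z),\mu-\db Z)$ preserves $\mathcal E(\eta,\mu\Omega)$ and $\eta^\perp$.
\end{enumerate}
\end{lemma}

\begin{proof}
We have $Q(\eta)=4\|\db\eta\|^2-8\|(\db\eta)^\top\|^2$. Since $\eta_{\bar z}\cdot\Phi_z=0$, we can write $(\db\eta)^\top=\mu\Omega$, which gives (1). For (2), expand and use $\|\db U\|=\|\db\bar U\|$ and $\re\langle\db\eta,\db U\rangle=\re\langle\db\eta,\db\bar U\rangle$. Part (3) is the case $U=-\Omega(Z)$, because $\Phi_z\cdot\Phi_z=\Phi_z\cdot\Phi_{zz}=0$.
\end{proof}

\section{Statement and proof of the main results}

\begin{theorem}\label{thm:four}
Let $\s^4$ carry any conformally round metric, with scalar curvature $\rho$, and let $\Phi:\Sigma\to\s^4$ be a minimal immersion of a complete non-compact surface. For each $\varepsilon>0$ and each compact set $\Sigma_0\subset\Sigma$, there is a normal section $\eta$, compactly supported in $\Sigma-\Sigma_0$, such that
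\[
Q(\eta)<\int_\Sigma\Big(\varepsilon-\frac\rho6\Big)|\eta|^2 .
\]
In particular, if $\rho>0$ then $\Index(\Phi)=\infty$.
\end{theorem}

\begin{proof}
The last assertion follows from the first by taking sections with disjoint supports. Suppose, for a contradiction, that $Q_0(\eta)\geq\varepsilon\|\eta\|^2$ outside $\Sigma_0$.

Let $f,h$ be sections of $\mathcal S$ compactly supported in $\Sigma-\Sigma_0$, and write $d_y$ for $d_y\circ\Phi$. Lemma~\ref{lm:id}(1) and the identity $d_y^2+d_{-y}^2=4$ give
\begin{equation}\label{eq:H}
\|d_yf\|\leq C\|d_yDf\|,\qquad\|f\|\leq C\|Df\| .
\end{equation}
By \eqref{eq:pair}, there are dual bases in which each pair consists of a spinor vanishing at $y$ and a spinor vanishing at $-y$. So both parts of Lemma~\ref{lm:id} and the Cauchy--Schwarz inequality for $Q_0$ give
\begin{equation}\label{eq:U}
\Big|\int_\Sigma\langle Df,h\rangle\Big|\leq C\big(\|d_yDf\|\,\|Dh\|+\|Df\|\,\|d_yDh\|\big).
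\end{equation}
The constants do not depend on $y$. As $\Sigma$ is complete, $D$ is essentially self-adjoint, and these inequalities extend to all sections in its $L^2$ domain which vanish near $\Sigma_0$.

{\it Step 1: a Green operator.} By \eqref{eq:H} and Rellich's theorem, $D$ has closed range and finite-dimensional kernel. Let $\{k_i\}$ be a basis of the kernel. Choose smooth compactly supported $\theta_i$ with $\int\langle\theta_i,k_l\rangle=\delta_{il}$, and put $\Pi\gamma=\sum_i(\int\langle\gamma,k_i\rangle)\theta_i$. Then $G=(1-\Pi^*)D^{-1}(1-\Pi)$ is bounded and self-adjoint, and
\[
DG=1-\Pi,\qquad GD=1-\Pi^* .
\]
Its kernel $G(z,p)$ is smooth off the diagonal. Enlarge $\Sigma_0$ to contain the supports of the $\theta_i$.

Let $\chi$ be a smooth function which vanishes near $\Sigma_0$ and equals $1$ outside a compact set $\Sigma_1$. For $R\geq1$ put $W_R=\{p:\operatorname{dist}(p,\Sigma_1)>R\}$, which is not empty. For $\gamma\in L^2(W_1)$,
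\begin{equation}\label{eq:par}
D(\chi G\gamma)=\gamma+\nabla\chi\cdot G\gamma .
\end{equation}
By interior estimates, $\gamma\mapsto G\gamma(z)$ is bounded on $L^2(W_1)$, uniformly for $z\in\operatorname{supp}\nabla\chi$. Hence
\[
e(R)^2=\int_\Sigma\int_{W_R}|\nabla\chi(z)|^2|G(z,p)|^2\,dp\,dz
\]
is finite and non-increasing. For $\gamma\in L^2(W_R)$, the last term of \eqref{eq:par} has norm at most $e(R)\|\gamma\|$.

{\it Step 2: the weight cancels the pole.} Let $p\in W_1$ and $y=\Phi(p)$. The function $\operatorname{dist}(p,\cdot)^{-2}$ is not integrable near $p$. Normalizing its restrictions to suitable shrinking annuli, we obtain $L^2$ sections $\gamma_n$ which converge to any given Dirac mass at $p$ and satisfy $\|d_y\gamma_n\|\to0$. Apply the first inequality of \eqref{eq:H} to $\chi G\gamma_n$, use Fatou's lemma, and integrate in $p$. We get
\begin{equation}\label{eq:HS}
\int_{W_R}\int_{W_R}|\Phi(z)-\Phi(p)|^2|G(z,p)|^2\,dz\,dp\leq Ce(R)^2 .
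\end{equation}
On $W_R$ the kernel is a fundamental solution of $D$, so it does not vanish identically off the diagonal. Therefore
\begin{equation}\label{eq:pos}
e(R)>0\quad\text{for all }R .
\end{equation}

{\it Step 3: the Green operator is small at infinity.} Given $t>0$, partition $\s^4$ into finitely many Borel sets of diameter at most $t$. Call two of them neighbours if their distance is at most $t$. The number of neighbours of each set can be bounded independently of $t$. The partition splits the compression $G_R$ of $G$ to $L^2(W_R)$ into blocks.

By \eqref{eq:HS}, the blocks of non-neighbours together have Hilbert--Schmidt norm at most $Ce(R)/t$. If $\gamma,\gamma'\in L^2(W_R)$ are supported over two neighbours, apply \eqref{eq:U} to $\chi G\gamma$ and $\chi G\gamma'$, with $y$ in one of the two sets. By \eqref{eq:par},
\[
\Big|\int\langle\gamma,G\gamma'\rangle\Big|\leq C(t+e(R))\|\gamma\|\,\|\gamma'\| .
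\]
Taking $t=e(R)^{1/2}$ we obtain $\|G_R\|\leq Ce(R)^{1/2}$. If $f$ is in the domain of $D$ and vanishes outside $W_R$, then $f=GDf$, and so
\begin{equation}\label{eq:small}
\|f\|\leq C_0\,e(R)^{1/2}\|Df\| ,
\end{equation}
with $C_0$ independent of $R$.

{\it Step 4: iteration.} For $z\in\operatorname{supp}\nabla\chi$, the columns of $G(\cdot,z)$ are $L^2$ solutions of $Df=0$ on $W_1$. Multiply them by a cut-off function which vanishes outside $W_R$, equals $1$ on $W_{R+\ell}$ and has gradient at most $1/\ell$. Applying \eqref{eq:small} and integrating in $z$,
\[
e(R+\ell)\leq C_0\,\ell^{-1}e(R)^{3/2}.
\]
Put $R_0=1$ and $R_{n+1}=R_n+2C_0e(R_n)^{1/2}$. Then $e(R_{n+1})\leq e(R_n)/2$. So the $R_n$ converge to a finite number, at which $e$ vanishes. This contradicts \eqref{eq:pos}.
\end{proof}

\begin{corollary}
On any complete non-compact minimal surface of the unit sphere $\s^4$, the form $Q(\eta)+\lambda\|\eta\|^2$ has infinite index for every $\lambda<2$.
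\end{corollary}

\begin{remark}
The constant $2$ is optimal. By \eqref{eq:Q0}, $Q_0\geq0$ on superminimal surfaces ($B=0$), and there are complete non-compact ones \cite{F}.
\end{remark}

\begin{remark}
To recover Urbano's theorem for $\s^3$, give $\s^4$ a conformally round metric which is the product $\s^3\times(-1,1)$ near the equator. There $\rho=6$, and for a minimal surface of $\s^3$ the new normal direction adds only a Dirichlet integral to $Q$. So Theorem~\ref{thm:four} gives infinite index in $\s^3$.
\end{remark}

Next we see that Theorem~\ref{thm:four} has no analogue in higher dimensions.

\begin{theorem}\label{thm:five}
For each $n\geq5$ there is a conformally round metric on $\s^n$, with positive scalar curvature, which admits a complete stable minimal immersion of the open disc.
\end{theorem}

\begin{proof}
Write $x=(x',x'')\in\R^4\times\R^{n-4}$. The functions $u_1=2(1+|x|^2)^{1-n/2}$ and $u_2=1-|x''|^2/8$ are strictly superharmonic and positive on $|x|\leq2$. We have $u_2<u_1$ near $0$ and $u_1<u_2$ near $|x|=2$. Let $u$ be their regularized minimum on this ball, extended by $u_1$ outside. Then $\Delta u<0$, and $u^{4/(n-2)}|dx|^2$ extends to a metric of positive scalar curvature on $\s^n$. Near $0$, the subspace $\R^4=\C^2$ is flat and totally geodesic.

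Jones \cite{J} constructed a complete bounded holomorphic immersion of the disc in $\C^2$. Scale it into the ball $|x'|<r$. It is stable in $\C^2$, and the remaining normal directions contribute at least $\int|\nabla v|^2-C|v|^2$ to $Q$, with $C$ independent of $r$. On the surface $\Delta|x'|^2=4$, and integration by parts gives $\|v\|\leq r\|\nabla v\|$. So the surface is stable for small $r$.
\end{proof}

For the round metric this argument is not available, since every normal direction has a negative curvature term. We need a Euclidean minimal surface whose Jacobi operator has a spectral gap.

\begin{theorem}\label{thm:six}
For each $n\geq6$ and each $\lambda>0$, there is a minimal immersion of a complete non-compact orientable surface in the unit sphere $\s^n$, with bounded curvature, such that $Q(\eta)\geq\lambda\|\eta\|^2$ for all compactly supported normal sections $\eta$.
\end{theorem}

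\begin{proof}
{\it Step 1: the pieces.} Take $E,\phi,N$ from Lemma~\ref{lm:bundle}, with $M$ generic. Then $M\not\cong M'$, and $N\cong K\otimes N^*$ has no cohomology. We regard $\phi$ as a nowhere vanishing $E$-valued holomorphic $1$-form. Write $[v]=v'+v''\in M\oplus M'$ for the class of $v\in E$. We identify $M\otimes M'$ with $K$ by $u'v''-u''v'=\det(\phi,u,v)$, where $\det$ is parallel and of unit length.

The class $[\nabla\phi]$ is a holomorphic section of $K^2M\oplus K^2M'$. It is not zero, because $E$ is irreducible. Interchanging $M$ and $M'$ if necessary, we assume that its second component is not identically zero. Both summands have positive degree and they are not isomorphic. So there are distinct points $a_1,a_2$ at which, respectively, the second and the first component vanish. Choose another point $b_1$ where the second component does not vanish, and a point $b_2$ close to $b_1$, to be fixed in Step 2.

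At each of these four points take a centred coordinate $z$ and a parallel unitary frame $e_1,e_2,e_3$ of $E$ such that, at the centre:
\begin{itemize}
\item $\phi=e_1dz$;
\item $[e_2]\in M$ at $a_1,b_1,b_2$, and $[e_2]\in M'$ at $a_2$;
\item $\det(e_1,e_2,e_3)$ is $1$ at $a_1,b_1$, and $-1$ at $a_2,b_2$.
\end{itemize}
Writing $\phi=(\phi_1,\phi_2,\phi_3)dz$, we have
\begin{equation}\label{eq:osc}
\phi_3=O(z^2)\ \text{ at }a_i,\qquad\phi_3=\alpha_iz+O(z^2)\ \text{ at }b_i,
\end{equation}
and we may take $\alpha_i>0$. The choices can be made so that $e_3$ and $\alpha_2$ at $b_2$ tend to $e_3$ and $\alpha_1$ at $b_1$ as $b_2\to b_1$. After choosing $b_2$, multiply $\phi$ and the coordinates by a large constant, so that the four discs $|z|\leq2$ are disjoint and $\phi_1\neq0$ on them. This changes neither the frames nor $\alpha_1/\alpha_2$. The complement of the unit discs will be called the {\it thick part}.

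For a small angle $\theta>0$, put $s=\sin\theta$ and identify $E_{a_i}$ with $E_{b_i}$ by the real isometry
\[
\Lambda(v_1,v_2,v_3)=(v_1\cos\theta-sv_2,\ sv_1+v_2\cos\theta,\ -\bar v_3).
\]
The conjugation in the last entry will produce the gap.

The space obtained from $S$ by identifying $a_i$ with $b_i$ has fundamental group $\Gamma=\pi_1(S)*\mathbb Z*\mathbb Z$. Its universal covering is a tree of hyperbolic planes. Let $\tilde S$ be their disjoint union. Each edge of the tree joins a lift $a$ of some $a_i$ to a lift $b$ of $b_i$, and these lifts will be called {\it nodes}. Put
\[
p_b=\Lambda e_1=(\cos\theta,s,0),\qquad p_a=\Lambda^{-1}e_1=(\cos\theta,-s,0).
\]
Fix a cut-off function $\kappa(z)$ equal to $1$ on $|z|\leq1$ and supported in $|z|<2$.

{\it Step 2: an estimate on the tree.} Consider the following compactly supported data on $\tilde S$: an $H^1$ section $v$ of $E$, harmonic on the unit discs; an $L^2$ Beltrami differential $\mu$ on the thick part; and a complex number $\delta$ for each edge. Define
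\begin{gather*}
\xi=\mu\phi+\sum_{\text{nodes }x}\delta\,p_x\frac{\db\kappa}{z},\qquad \nu^2=\|\mu\|^2+\|\delta\|^2,\\
m^2=\|\db v-\xi\|^2+\sum_{\text{edges}}|v(b)-\Lambda v(a)|^2 .
\end{gather*}
The Poincar\'e inequality of the hyperbolic plane gives $\|v\|_{H^1}\leq C(m+\nu)$.

{\it We claim that, for suitable $b_2$ and $\theta$, there is always a compactly supported vector field $Z$, holomorphic on the unit discs and zero at the nodes, such that}
\begin{equation}\label{eq:model}
\|\delta\|+\|\mu-\db Z\|\leq Cm,\qquad\|Z\|_{H^1}\leq C(m+\nu).
\end{equation}

On the unit discs $\xi=0$, so the antiholomorphic part of $v-v(0)$ is $O(m)$ in $H^1$. Subtracting an extension of it, we may assume that $v$ is holomorphic there. Let
\[
f=\Big[v-\sum_x\delta\,p_x\kappa/z\Big].
\]
Off the nodes, $\db f=[\db v-\xi]$. Near a node use the frame $[e_2],[e_3]$ of $N$, noting that $[e_1]=-(\phi_2[e_2]+\phi_3[e_3])/\phi_1$. The first coordinate of $f$ has at most a simple pole, with residue $s\delta$ at $a$ and $-s\delta$ at $b$. The second is holomorphic, and by \eqref{eq:osc} its value at the node is
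\[
u_a=v_3(a),\qquad u_b=v_3(b)+\alpha\delta\cos\theta,
\]
where $\alpha=\alpha_i$ on the edges over $(a_i,b_i)$. Hence
\begin{equation}\label{eq:delta}
\alpha\delta\cos\theta=u_b+\bar u_a+O(m)\quad\text{in }\ell^2 .
\end{equation}
Let $f_0$ be obtained from $f$ by subtracting the poles $\pm s\delta[e_2]\kappa/z$. With constants independent of $\theta$,
\begin{equation}\label{eq:f0}
\|u\|\leq C\|f_0\|,\quad\|\delta\|\leq C(\|f_0\|+m),\quad\|\db f_0\|\leq C(m+s\|\delta\|).
\end{equation}

We show that $\|f_0\|\leq m/s^2$ when $\theta$ is small. Otherwise there are data with $\theta\to0$, $\|f_0\|=1$ and $m<s^2$. In particular $\|\db f_0\|\to0$. By our choice of frames, the $1$-form $f'f''$ has residue $c_xs\delta u_x+O(s^2|\delta|^2)$ at a node $x$. Here $c_x=-1$ over $b_1$, and $c_x=1$ otherwise. By Stokes' theorem the sum of all residues is $O(m)$. Dividing by $s$ and using \eqref{eq:delta},
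\begin{equation}\label{eq:res}
\sum_{\text{edges}}\frac{\alpha_1}{\alpha}\big(|u_a|^2+c_bu_b^2+u_au_b+c_b\bar u_au_b\big)\longrightarrow0 .
\end{equation}
Fix discs around $a_1,a_2,b_1$, independent of $b_2$, which contain the coordinate discs. Solving $\db$ locally, we can make $f_0$ holomorphic over them, at the cost of changing $f_0$ and $u$ by $o(1)$ in norm. Now we estimate the terms of \eqref{eq:res}.
\begin{itemize}
\item Up to fixed factors, $u_a$ is $f_0''(a)$ over $a_1$ and $f_0'(a)$ over $a_2$. By Lemma~\ref{lm:disc}(1), $\liminf\sum|u_a|^2\geq c_0>0$, with $c_0$ independent of $b_2$.
\item Pair each lift of $b_1$ with the nearby lift of $b_2$. The signs $c_b$ are opposite. So the Cauchy estimates give $\limsup|\sum(\alpha_1/\alpha)c_bu_b^2|\leq c_0/4$ if $b_2$ is close enough to $b_1$. We fix such a $b_2$, with $\alpha_1/\alpha_2\geq1/2$.
\item Choose a root of the tree and assign to each edge the adjacent plane farther from the root. This assignment is injective, so
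\[
\sum|u_a||u_b|\leq\|u\|\Big(\sum_{\text{planes}}\sup_{x}|u_x|^2\Big)^{1/2}.
\]
The right side tends to zero by Lemma~\ref{lm:disc}(2).
\end{itemize}
These facts contradict \eqref{eq:res}.

We now fix $\theta$ small. By \eqref{eq:f0}, $\|\delta\|+\|[v]\|\leq Cm$. In particular the values of $v_2$ at the nodes are $O(m)$ in $\ell^2$. Since $s\neq0$, the bound on $v(b)-\Lambda v(a)$ gives the same for $v_1$. Choose a smooth splitting $\iota:N\to E$ on $S$ with image $\operatorname{span}(e_2,e_3)$ on the unit discs, and write $v=\phi(Z_0)+\iota[v]$. The component of $\db v-\xi$ along $\phi$ shows that $\|\mu-\db Z_0\|\leq Cm$. So $Z=Z_0-\sum_xv_1(x)\kappa\,\partial_z$ satisfies \eqref{eq:model}.

{\it Step 3: opening the nodes.} From now on, $z$ is the coordinate at $b_i$ and $w$ the one at $a_i$. For small $t>0$, the identifications $zw=t$ give a compact surface $S_t$ of genus $g+2$. It consists of the thick part and two {\it necks} $t\leq|z|\leq1$.

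We use as parameters a form $\tau\in H^0(S,K\otimes\bar E)$ and, for each neck, a number $\zeta\in\C$ and a real vector $r\in\R^4=\operatorname{span}_\C(e_1,e_2)$. Extend the real flat bundle underlying $E$ across the neck by
\[
\Lambda_t=\exp(t^2\Xi)\Lambda,\qquad\Xi(v)=\zeta(-\bar v_2,\bar v_1,0).
\]
This gives a flat orthogonal bundle $\mathcal V\to S_t$ of rank $6$. Over the thick part $\mathcal V\otimes\C=E\oplus\bar E$, and both summands are isotropic.

We look for a holomorphic form $\Omega$ with values in $\mathcal V\otimes\C$ which on each neck, in the frame of $b_i$, reads
\[
\Omega=\big(P(z)-R(w)+t^2r\big)\frac{dz}z,\qquad P=\sum_{k\geq1}P_kz^k,\quad R=\sum_{k\geq1}R_kw^k .
\]
Its principal parts on $S$ must be $(t^2r-R(t/z))dz/z$ at $b_i$ and $-\Lambda_t^{-1}(t^2r+P(t/w))dw/w$ at $a_i$. Since $H^1(K\otimes E)=H^1(K\otimes\bar E)=0$, there is a bounded linear operator $\mathcal G$, preserving both summands, which produces a form with given principal parts. We require
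\[
\Omega=\phi+t^2\tau+\mathcal G(\text{principal parts}).
\]
This is a linear fixed point equation for the bounded holomorphic functions $P,R$ on the discs of radius $2$, and its operator has norm $O(t)$. So it has a unique solution, real analytic in $t$ and the parameters.

For bounded parameters, on the thick part and for the regular parts on the discs, $\Omega=\phi+O(t)$. Moreover the $\bar E$-component is $O(t^2)$, because the principal parts of order $t$ are multiples of $p_a,p_b\in E$. Together with \eqref{eq:osc} this gives
\[
P_1\cdot R_1=O(t^2),\qquad P_2\cdot R_1,\ P_1\cdot R_2,\ P_2\cdot R_2=O(t).
\]

On a neck, expand $\Omega\cdot\Omega/(dz/z)^2$ in non-negative powers of $z$ and of $w$. The coefficients of $1,z,w$ are
\begin{gather*}
q_0=t^4r\cdot r-2\sum t^kP_k\cdot R_k,\\
q_1=2t^2r\cdot P_1-2\sum t^kP_{k+1}\cdot R_k,\qquad q_2=-2t^2r\cdot R_1-2\sum t^kP_k\cdot R_{k+1}.
\end{gather*}
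Let $q_3$ collect the values of $\Omega\cdot\Omega$ at $3g-3$ points of the thick part which determine the elements of $H^0(S,K^2)$. For small $t$, these $3g+3$ functionals are coordinates on $H^0(S_t,K^2)$. Indeed, normalized differentials killed by all of them would subconverge, as $t\to0$, to a non-zero element of $H^0(S,K^2)$ vanishing at the chosen points.

The map $(q_1/t^2,q_2/t^2,q_3/t^2,q_0/t^3)$ extends analytically to $t=0$. There it is affine in $(r,\tau,\zeta)$, with block triangular linear part. Up to non-zero factors, the diagonal blocks are
\[
r\mapsto(r\cdot e_1,r\cdot p_b),\qquad\tau\mapsto\phi\cdot\tau\in H^0(S,K^2),\qquad\zeta\mapsto e_1\cdot\Xi p_b .
\]
The first and the last are invertible because $s\neq0$. The second is invertible because $\bar E\cong E^*$ and $K\otimes N^*$ has no cohomology. By the implicit function theorem, for small $t$ there are bounded parameters with $\Omega\cdot\Omega=0$. Moreover, near them,
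\begin{equation}\label{eq:hopf}
(r,\tau,\zeta)\mapsto\Omega\cdot\Omega\in H^0(S_t,K^2)\ \text{ is a local diffeomorphism.}
\end{equation}
The form $\Omega$ has no zeros. Where $z$ and $w$ are both small, its leading term is $(ze_1-wp_b)dz/z$. Elsewhere it is close to $\phi$.

Let $\Sigma\to S_t$ be the covering with group $\Gamma$ obtained by joining the planes of $\tilde S$ by necks. Its fundamental group is generated by loops around the necks. On these loops $\mathcal V$ has trivial holonomy and, since $r$ is real, $\re\Omega$ has no period. So $\Phi=2\re\int\Omega$ is a $\Gamma$-equivariant minimal immersion $\Sigma\to\R^6$. As $\Gamma$ is not amenable, the Laplacian of $\Sigma$ has a spectral gap \cite{B}.

{\it Step 4: the gap for $Q$.} Here $c$ and $C$ do not depend on $t$. On each neck let $\chi$ be a fixed smooth function of $|z|/\sqrt t$, equal to $0$ for $|z|\leq\sqrt t$ and to $1$ for $|z|\geq2\sqrt t$.

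Fix a compactly supported normal section $\eta_0$. Among the pairs $(\eta,\hat\mu)$ obtained from it by Lemma~\ref{lm:E}(1),(3), with vector fields of class $H^1$, consider those for which
\begin{equation}\label{eq:gauge}
\hat\mu=\mu+\sum_{\text{necks}}\frac\delta t\,\db\chi\;z\partial_z,\qquad\mu\text{ supported in the thick part}.
\end{equation}
Such pairs exist, since $\db$ can be solved on an annulus. Let $\nu_0$ be the infimum of $\nu=(\|\mu\|^2+\|\delta\|^2)^{1/2}$ over them.

Given such a pair, put $U=(\delta/t)((\chi-1)P-\chi R)$ on each neck, and cut it off in the thick part by $\kappa(z)$ and $\kappa(w)$. On the necks $\hat\mu\Omega-\db U=t\delta r\,\db\chi$. On the thick part near a node $x$, $U=-\delta p_x\kappa/z+O(t|\delta|)$ in the coordinate of $x$. Hence, with $\xi$ as in Step 2,
\[
\|\hat\mu\Omega-\db U-\xi\|\leq Ct\nu .
\]

We apply Lemma~\ref{lm:E}(2), and claim that its last integral is $O(\sqrt t\,\nu^2)$. On the thick part both factors lie in the isotropic bundle $E$, up to errors $O(t\nu)$. On a neck only the support of $d\chi$ contributes. There, by \eqref{eq:osc} and Step 3, the components of $P,R,zP_z,wR_w$ along
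\[
\operatorname{span}(e_1,e_2),\quad\operatorname{span}(\bar e_1,\bar e_2),\quad e_3,\quad\bar e_3
\]
are respectively $O(t^{1/2})$, $O(t^{5/2})$, $O(t)$, $O(t^{3/2})$. So all products of these vectors with each other and with $t^2r$ are $O(t^{5/2})$. They are multiplied by $\delta^2/t^2$, which proves the claim. Thus $\eta_1=\eta-2\re U$ satisfies
\begin{equation}\label{eq:a}
\tfrac14Q(\eta_0)\geq\mathcal E(\eta_1,\xi)-t\|\db\eta_1\|^2-C\sqrt t\,\nu^2 .
\end{equation}

Write $\eta_1=v+\bar v$ on the thick part, with $v\in E$, and extend $v$ harmonically to the unit discs of $\tilde S$. The $k$-th Fourier mode on a neck has at least $\tanh(|k\log t|/2)\geq1-2t$ times the energy of its two harmonic extensions, for $k\neq0$. Adding the mode $k=0$,
\[
\|\db\eta_1\|^2\geq2(1-2t)\|\db v\|^2+\frac c{|\log t|}\sum|v(b)-\Lambda_tv(a)|^2 .
\]
Insert this in \eqref{eq:a}. Since $\Lambda_t-\Lambda=O(t^2)$ and $\|v\|_{H^1}\leq C(m+\nu)$, for small $t$ we get
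\begin{equation}\label{eq:b}
Q(\eta_0)\geq\frac{c\,m^2}{|\log t|}-C\sqrt t\,\nu^2 .
\end{equation}

Now take $Z$ from \eqref{eq:model}. On the two discs of an edge write it as $\ell_bz\partial_z+Z_b$ and $\ell_aw\partial_w+Z_a$, where $Z_a,Z_b$ vanish to second order. Extend it over the neck as
\[
Z_a+Z_b+(\chi\ell_b-(1-\chi)\ell_a)z\partial_z,
\]
cutting off $Z_a$ and $Z_b$ by $\kappa$ in the thick part on the opposite side, where they are $O(t\|Z\|)$. By Lemma~\ref{lm:E}(3), this field gives a new pair of the form \eqref{eq:gauge}. Its data are $\delta-t(\ell_a+\ell_b)$ and $\mu-\db Z+O(t\|Z\|)$. So $\nu_0\leq Cm+Ct\nu$, and \eqref{eq:b} gives
\[
\nu_0^2\leq C|\log t|\big(Q(\eta_0)+C\sqrt t\,\nu^2\big).
\]
Fix $t$ small and let $\nu\to\nu_0$. Then $\nu_0^2\leq C_tQ(\eta_0)$. Finally, $\eta_0=\eta^\perp$, so \eqref{eq:a} and the spectral gap of the Laplacian give
\[
\|\eta_0\|^2\leq2\|\eta_1\|^2+8\|U\|^2\leq C_t(Q(\eta_0)+\nu^2).
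\]
Letting $\nu\to\nu_0$ again, we conclude that $Q(\eta_0)\geq c_t\|\eta_0\|^2$.

{\it Step 5: from $\R^6$ to the sphere.} For $k\geq0$ let $X_k$ be the simply connected $6$-dimensional space form of curvature $k$. These spaces and their isometry groups form smooth families.

Let $\mathcal B$ be a small closed ball of parameters around the solution in \eqref{eq:hopf}. Each of its points gives an action of $\Gamma$ on $X_0$ and an equivariant harmonic map $\Sigma\to X_0$. The Laplacian of $\mathcal V$ on $S_t$ is invertible, as $\mathcal V$ has no parallel sections. By the implicit function theorem, every nearby action on $X_k$, with $k$ small, has a $C^\infty$-close equivariant harmonic map, depending continuously on the action.

We approximate the family of actions over $\mathcal B$ by a continuous family of actions on $X_k$ with $k>0$. The free factors of $\Gamma$ impose no condition. On $\pi_1(S)$ the linear holonomy is fixed, and lies in $SU(3)\subset SU(4)=\mathrm{Spin}(6)$. Irreducible representations of $\pi_1(S)$ in $SU(4)$ are dense, by \cite{NS} and the density of stable bundles. Replace the linear holonomy by a nearby irreducible one. The translation parts can be deformed with it, because $H^2(\pi_1(S),\R^6)=0$ and so the space of cocycles has locally constant dimension.

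Now there are no invariant vectors in $\R^6$ or in $\mathfrak{so}(6)$. By Poincar\'e duality $H^2(\pi_1(S),\mathfrak{so}(6)\ltimes\R^6)=0$. This means that the defining relation of $\pi_1(S)$ is a submersion at these actions (see \cite{G}). So the whole family continues to small $k>0$.

The Hopf differentials of the new harmonic maps define a continuous map on $\mathcal B$ which is uniformly close to \eqref{eq:hopf}. By degree theory it has a zero. We obtain an equivariant minimal immersion $\Sigma\to X_k$, as close to $\Phi$ on a fundamental domain as we wish. Since $\Sigma/\Gamma$ is compact, it is complete and has bounded curvature, and the coefficients of its Jacobi operator are uniformly close to those of $\Phi$. The inequality of Step 4 also controls the $H^1$ norm, so it persists, with a constant independent of $k$. The same is true for the gap of the Laplacian.

After rescaling to the unit sphere $\s^6$, both gaps are at least $c/k$. For $n>6$, include $\s^6$ totally geodesically in $\s^n$. Each new normal direction contributes $\int|\nabla v|^2-2v^2$ to $Q$. Taking $k$ small completes the proof.
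\end{proof}

\begin{thebibliography}{BFGK}

\bibitem[AMP]{AMP} C. Arezzo, M. Micallef and G. P. Pirola, Stable minimal surfaces of finite total curvature, Comm. Anal. Geom. 10 (2002).

\bibitem[BFGK]{BFGK} H. Baum, T. Friedrich, R. Grunewald and I. Kath, Twistors and Killing spinors on Riemannian manifolds, Teubner, 1991.

\bibitem[B]{B} R. Brooks, The fundamental group and the spectrum of the Laplacian, Comment. Math. Helv. 56 (1981).

\bibitem[CLW]{CLW} A. Carlotto, Y. Li and Z. Wang, Morse index characterization of the Veronese projective plane, arXiv:2610.35820.

\bibitem[CW]{CW} T.-K. A. Chow and Y. Wang, Rigidity and flexibility under positive isotropic curvature, arXiv:2609.11702.

\bibitem[EM]{EM} N. Ejiri and M. Micallef, Comparison between second variation of area and second variation of energy of a minimal surface, Adv. Calc. Var. 1 (2008).

\bibitem[FC]{FC} D. Fischer-Colbrie, On complete minimal surfaces with finite Morse index in three-manifolds, Invent. Math. 82 (1985).

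\bibitem[FCS]{FCS} D. Fischer-Colbrie and R. Schoen, The structure of complete stable minimal surfaces in 3-manifolds of non-negative scalar curvature, Comm. Pure Appl. Math. 33 (1980).

\bibitem[F]{F} F. Forstneri\v c, The Calabi--Yau property of superminimal surfaces in self-dual Einstein four-manifolds, J. Geom. Anal. 31 (2021).

\bibitem[FT]{FT} G. Franz and F. Trinca, On the stability of minimal submanifolds in conformal spheres, arXiv:2211.01106.

\bibitem[G]{G} W. Goldman, The symplectic nature of fundamental groups of surfaces, Adv. Math. 54 (1984).

\bibitem[J]{J} P. Jones, A complete bounded complex submanifold of $\C^3$, Proc. Amer. Math. Soc. 76 (1979).

\bibitem[L]{L} M. Li, On complete stable minimal surfaces in 4-manifolds with positive isotropic curvature, arXiv:1011.1719.

\bibitem[LR]{LR} F. J. L\'opez and A. Ros, Complete minimal surfaces with index one and stable constant mean curvature surfaces, Comment. Math. Helv. 64 (1989).

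\bibitem[M]{M} M. Micallef, Stable minimal surfaces in Euclidean space, J. Differential Geom. 19 (1984).

\bibitem[MW]{MW} M. Micallef and J. Wolfson, The second variation of area of minimal surfaces in four-manifolds, Math. Ann. 295 (1993).

\bibitem[NS]{NS} M. S. Narasimhan and C. S. Seshadri, Stable and unitary vector bundles on a compact Riemann surface, Ann. of Math. 82 (1965).

\bibitem[R]{R} A. Ros, One-sided complete stable minimal surfaces, J. Differential Geom. 74 (2006).

\bibitem[Si]{Si} J. Simons, Minimal varieties in Riemannian manifolds, Ann. of Math. 88 (1968).

\bibitem[St]{St} D. Stryker, A spinor proof of the classification of stable minimal surfaces in $\R^3$, arXiv:2604.18922.

\bibitem[T]{T} M. Traizet, An embedded minimal surface with no symmetries, J. Differential Geom. 60 (2002).

\bibitem[U]{U} F. Urbano, Second variation of one-sided complete minimal surfaces, Rev. Mat. Iberoam. 29 (2013), 479--494.

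\bibitem[X]{X} Complete stable minimal surfaces in $\R^4$ are holomorphic, preprint, arXiv:2612.21105.

\end{thebibliography}

\end{document}
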